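\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\operatorname{M}}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\CB}{\operatorname{CB}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
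\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Finiteness]{Finiteness of conformal blocks morphisms on $\Mb_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each $n$ the conformal blocks divisors on $\Mb_{0,n}$, taken over all simple Lie algebras, levels and weights, define only finitely many contractions, and that the closed cone they span contains only finitely many extremal rays of the nef cone. Both statements come from an inequality between intersection numbers that is uniform in the Lie theoretic data. We also describe the fibers of every conformal blocks morphism by monomials in cross-ratios.
\end{abstract}

\maketitle

\section{Introduction}

A simple complex Lie algebra $\frg$, a positive integer $\ell$, and dominant integral weights $\vec\lambda=(\lambda_1,\dots,\lambda_n)$ of level at most $\ell$ determine a vector bundle of conformal blocks $\VV=\VV_{\frg,\vec\lambda,\ell}$ on the moduli space $\Mb_{0,n}$ \cite{TUY}. By \cite[Lemma 2.5]{Fakh}, $\VV$ is a quotient of the constant bundle whose fiber is the space of coinvariants $A_{\frg,\vec\lambda}=(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n})_{\frg}$. The conformal blocks divisor $\DD=\DD_{\frg,\vec\lambda,\ell}=c_1(\VV)$ is therefore base point free. It is the pullback of the hyperplane class under
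\[
\phi_{\DD}:\ \Mb_{0,n}\longrightarrow \operatorname{Grass}^{quo}(\operatorname{rk}\VV,A_{\frg,\vec\lambda})\hookrightarrow\mathbb{P}.
\]
We call the first map in the Stein factorization of $\phi_{\DD}$ the \emph{contraction} of $\DD$.

Neither $\frg$ nor $\ell$ is bounded, so this construction gives infinitely many nef divisors on a fixed variety. One of the main reasons for studying them has been to learn how much of the geometry of $\Mb_{0,n}$ they see. In the introduction to \cite{BGM}, Belkale, Gibney and Mukhopadhyay point out that infinitely many of them might span extremal rays of the nef cone. They present their nonvanishing problem as a first step towards knowing what these divisors contract.

\begin{question}\label{Question}
For fixed $n$, do conformal blocks divisors span infinitely many extremal rays of $\Nef(\Mb_{0,n})$? Do they define infinitely many contractions? What are the fibers of these contractions?
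\end{question}

The F-conjecture \cite{GKM} would make the nef cone polyhedral, and so settle the first two questions. It holds for $n\le 8$ \cite{FM}, but Alexeev has recently shown that it fails for all large $n$ \cite{Alexeev}. Nor is $\Mb_{0,n}$ a Mori dream space once $n\ge7$ \cite{CT,Braun}. Finiteness results for arbitrary $n$ have been limited to special families, in which the divisors can be computed: type A at level one \cite{GG}, and certain bundles of rank one \cite{Kaz,Hobson}, for example. Here we answer Question \ref{Question} with no restriction on $\frg$, $\ell$ or $\vec\lambda$.

\medskip
\emph{Overview:}
\begin{enumerate}
\item For each $n$, conformal blocks divisors give only finitely many contractions and finitely many extremal rays. The statement on rays remains true if sums and limits are allowed (Theorem \ref{Finite}), and it extends to all genera (Corollary \ref{Genus}).
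\smallskip
\item Whether a curve is contracted depends only on which boundary divisors it meets. Ampleness of all conformal blocks divisors, and of their sums and limits, can be tested on one finite set of curves (Corollary \ref{Test}).
\smallskip
\item These results follow from one inequality, in which $\frg$, $\ell$ and $\vec\lambda$ do not appear (Theorem \ref{Inequality}).
\smallskip
\item Every fiber of a conformal blocks contraction is a connected component of a level set of monomials in cross-ratios (Theorem \ref{Fibers}). This also gives a nonvanishing criterion in all types (Corollary \ref{Nonvanishing}).
\end{enumerate}

\subsubsection{Notation}
We work over $\CC$, fix $n\ge 4$, and put $X=\Mb_{0,n}$. The boundary divisors $\delta_I$ of $X$ are indexed by
\[
\mb=\{I\subseteq\{1,\dots,n-1\}\ :\ 2\le |I|\le n-2\}.
\]
They cross normally, they span $\Pic(X)_{\RR}=N^1(X)_{\RR}$, and $\delta_I$ meets $\delta_J$ only if $I$ and $J$ are nested or disjoint \cite{Keel}. For $Z\subseteq X$ we let $\mb(Z)$ be the set of $I\in\mb$ with $\delta_I\cap Z\neq\emptyset$.

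Let $\theta$ be the highest root of $\frg$, $\rho$ the half sum of the positive roots, and $h^\vee$ the dual Coxeter number. The invariant form is scaled so that $(\theta,\theta)=2$. We write $P_\ell(\frg)$ for the set of dominant integral weights $\mu$ with $(\mu,\theta)\le\ell$, and set
\[
\kappa=\ell+h^\vee,\qquad c(\mu)=(\mu,\mu+2\rho).
\]

\subsection{Finiteness of contractions and of extremal rays}

Let $\CB_n\subseteq\Nef(X)$ be the closure of the convex cone generated by the divisors $\DD_{\frg,\vec\lambda,\ell}$, for all $\frg$, all $\ell$, and all $\vec\lambda\in P_\ell(\frg)^n$.

\begin{theorem}\label{Finite}
Fix $n\geq 4$.
\begin{enumerate}
\item The cone $\CB_n$ meets the relative interiors of only finitely many faces of $\Nef(X)$.
\item The cone $\CB_n$ contains only finitely many extremal rays of $\Nef(X)$, and these are rational.
\item Conformal blocks divisors and their sums define only finitely many contractions of $X$, up to isomorphism of the target.
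\end{enumerate}
In each case the number is less than $2^{4^{n-1}}$.
\end{theorem}

The finite invariant that controls a divisor is the following.

\begin{definition}\label{Flat}
For $D\in\Pic(X)_{\RR}$, let $\Lambda(D)$ be the intersection of all subspaces of $\Pic(X)_{\RR}$ which contain $D$ and are spanned by classes of boundary divisors.
\end{definition}

\begin{theorem}\label{Perturb}
If $D\in \CB_n$, then $D+E$ is nef for every sufficiently small $E\in\Lambda(D)$.
\end{theorem}

In particular, two conformal blocks divisors with the same $\Lambda$ have the same contraction. The subspace $\Lambda(\DD)$ can be found by linear algebra from Fakhruddin's formula for the class of $\DD$ \cite{Fakh}.

\subsubsection{Applications}
The F-conjecture predicted that ampleness can be tested on finitely many curves. In Section \ref{FirstApp} we show that this much is true on $\CB_n$.

\begin{corollary}\label{Test}
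\begin{enumerate}
\item Let $D\in\CB_n$, and let $C\subseteq X$ be an irreducible curve. Then $D\cdot C=0$ if and only if $D$ lies in the span of the boundary divisors disjoint from $C$.
\item There are finitely many curves $C_1,\dots,C_m\subseteq X$ such that a class $D\in\CB_n$ is ample if and only if $D\cdot C_j>0$ for all $j$.
\end{enumerate}
\end{corollary}

In Section \ref{SecondApp} we combine Theorem \ref{Perturb} with \cite{GKM} to obtain finiteness on $\Mb_{g,n}$.

\subsection{A uniform inequality in all types}

A divisor class can be written as a combination of boundary divisors in many ways. We attach one such expression to each point of $X$, and bound its terms one at a time on curves through that point.

\begin{definition}\label{Adapted}
Let $D\in\Pic(X)_{\RR}$ and $x\in X$. A vector $\tau\in\RR^{\mb}$ is \emph{adapted to $(D,x)$} if
\begin{enumerate}
\item[(a)] $D=\sum_{I}\tau_I\delta_I$ in $\Pic(X)_{\RR}$;
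\item[(b)] $\tau_I=0$ whenever $x\in\delta_I$; and
\item[(c)] $D\cdot C\ge|\tau_I|\,(\delta_I\cdot C)$ for every $I\in\mb$ and every irreducible curve $C$ through $x$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{Inequality}
For every $D\in\CB_n$ and every $x\in X$ there is a vector adapted to $(D,x)$.
\end{theorem}

\subsection{The fibers of conformal blocks morphisms}\label{IntroFibers}

Let $M$ be the lattice of families of integers $m=(m_{ij})_{i\ne j}$ with $m_{ij}=m_{ji}$ and $\sum_{j\ne i}m_{ij}=0$ for all $i$, and let $N$ be the dual lattice. For $m\in M$, the function $\chi^m=\prod_{i<j}(z_i-z_j)^{m_{ij}}$ of the marked points is a unit on $\operatorname{M}_{0,n}$. Up to sign, these are the Laurent monomials in cross-ratios. On $X$ one has
\begin{equation}\label{div}
\operatorname{div}\chi^m=\sum_{I\in\mb}v_I(m)\,\delta_I,\qquad\text{where}\quad v_I(m)=\sum_{i<j,\ i,j\in I}m_{ij}.
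\end{equation}
The vectors $v_I\in N$ span $N_{\QQ}$. They are the rays of the tropicalization of $\operatorname{M}_{0,n}$ (cf.\ \cite{Tevelev}).

For a subspace $L\subseteq N_{\QQ}$, put $M_L=M\cap L^\perp$ and $U_L=X\setminus\bigcup_{v_I\notin L}\delta_I$. By \eqref{div}, the functions $\chi^m$ with $m\in M_L$ are units on $U_L$. They define a morphism to a torus,
\[
\chi_L:\ U_L\longrightarrow\operatorname{Hom}(M_L,\CC^*).
\]

\begin{theorem}\label{Fibers}
Let $\DD$ be a conformal blocks divisor, and let $Z$ be a connected component of a fiber of $\phi_{\DD}$. Let $L$ be the span of the $v_I$ with $I\in\mb(Z)$. Then $Z$ is a connected component of a fiber of $\chi_L$.
\end{theorem}

Fibers are regarded here as sets. The theorem applies to all of them, including special fibers and those contained in the boundary.

\subsection{A note on our methods}

Fakhruddin computed the class of $\DD$ from the residues of the Knizhnik--Zamolodchikov (KZ) connection \cite{Fakh}, and Lemma \ref{Residues} is a form of his computation. What we add is to use the fact that these residues are constant operators on $A_{\frg,\vec\lambda}^*$. They can therefore be evaluated at any point of $X$, and not only along their own boundary divisors. The resulting numbers are the coefficients $\tau_I$. To bound them we combine the sewing construction of \cite{TUY} with a standard inequality for weights of integrable modules \cite{Kac}. That inequality is strict, and its strictness is what gives Theorem \ref{Fibers} along the boundary.

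Fedorchuk asked whether every conformal blocks divisor is an effective sum of boundary divisors \cite{Fed}. By factorization, a positive answer would place $\CB_n$ inside a polyhedral subcone of $\Nef(X)$, and would give another route to finiteness. We do not answer his question, and we make no claim about the signs of the $\tau_I$; condition (c) takes the place of effectivity. We also do not decide whether $\CB_n$ is polyhedral, or whether F-curves suffice in Corollary \ref{Test}.

\section{Boundary expressions from the KZ connection}\label{KZSection}

In this section we fix $(\frg,\vec\lambda,\ell)$ with $r=\operatorname{rk}\VV>0$, and construct vectors that satisfy (a) and (b) of Definition \ref{Adapted}. Put
\[
H=A_{\frg,\vec\lambda}^*=(V_{\lambda_1}^*\otimes\dots\otimes V_{\lambda_n}^*)^{\frg},\qquad \WW=\VV^*,\qquad \ml=\wedge^r\WW .
\]
Then $\WW$ is a subbundle of $H\otimes\mathcal O_X$, and $\ml\cong\mathcal O_X(-\DD)$ is a line subbundle of $\wedge^rH\otimes\mathcal O_X$. The morphism $\phi_{\DD}$ sends $x$ to the line $\ml_x\subseteq\wedge^rH$. Endomorphisms of $H$ will always act on $\wedge^rH$ as derivations, so an endomorphism preserves $\WW_x$ if and only if it preserves $\ml_x$.

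\subsection{Casimir operators}
Let $\{J_a\}$ be an orthonormal basis of $\frg$, and let a superscript $(i)$ denote the action on the $i$th tensor factor. Set $\Omega_{ij}=\sum_aJ_a^{(i)}J_a^{(j)}$ and
\begin{equation}\label{Casimir}
\Gamma_I=\sum_a\Big(\sum_{i\in I}J_a^{(i)}\Big)^2=\sum_{i\in I}c(\lambda_i)+2\sum_{i<j,\ i,j\in I}\Omega_{ij}.
\end{equation}
These operators preserve $H$, and $\Gamma_I$ commutes with $\Gamma_J$ when $I$ and $J$ are nested or disjoint. Give each $V_{\lambda_i}^*$ a Hermitian inner product invariant under a fixed compact form of $\frg$. Then the $\Omega_{ij}$ are self-adjoint on $H$ and on $\wedge^rH$.

On $H$ one has $\sum_{j\ne i}\Omega_{ij}=-c(\lambda_i)$. The traceless parts $\Omega^0_{ij}\in\End(H)$ therefore satisfy $\sum_{j\neq i}\Omega_{ij}^0=0$, and so $(\Omega^0_{ij}/\kappa)$ is an element of $M\otimes\End(H)$. We regard it as a linear map
\[
\varrho:\ N_{\CC}\longrightarrow\End(H).
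\]
Its image is the span of the $\Omega_{ij}^0$, and $\varrho(v)$ is self-adjoint for $v\in N_{\RR}$. By \eqref{div} and \eqref{Casimir},
\begin{equation}\label{rhoI}
\varrho(v_I)-\frac{\Gamma_I}{2\kappa}\ \text{ is a scalar.}
\end{equation}

\subsection{The connection and its residues}
Let $\{m_a\}$ be a basis of $M$, with dual basis $\{m_a^\vee\}$. The form
\[
\omega=\sum_a\varrho(m_a^\vee)\,\dlog\chi^{m_a}
\]
on $X$ is independent of the basis. It has logarithmic poles, with residue $\varrho(v_I)$ along $\delta_I$. Its pullback to the space of $n$ distinct points of $\CC$ differs by a scalar-valued form from the KZ form $\frac1\kappa\sum_{i<j}\Omega_{ij}\dlog(z_i-z_j)$. Hence $d-\omega$ preserves $\WW$ and $\ml$ over $\operatorname{M}_{0,n}$ (Lemma \ref{KZ}).

Given $x\in X$, choose local equations $q_I$ for the $\delta_I$ with $I\in\mb(x)$. By \eqref{div}, the forms
\[
\eta_a=\dlog\chi^{m_a}-\sum_{I\in\mb(x)}v_I(m_a)\dlog q_I
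\]
are regular near $x$.

\begin{lemma}\label{Residues}
The operator $\varrho(v_I)$ acts on $\ml|_{\delta_I}$ by a real constant $\beta_I$, and $\DD=-\sum_I\beta_I\delta_I$. Put
\[
R_I=\varrho(v_I)-\beta_I\in\End(\wedge^rH).
\]
If $s$ generates $\ml$ near $x$, then there is a scalar $1$-form $\alpha_0$, regular near $x$, with
\begin{equation}\label{ODE}
ds=\Big(\sum_{I\in\mb(x)}R_I\dlog q_I+\sum_a\varrho(m_a^\vee)\,\eta_a+\alpha_0\Big)s.
\end{equation}
\end{lemma}

\begin{proof}
We have $ds-\omega s=\alpha s$ for a scalar $1$-form $\alpha$. Applying a linear form that does not vanish on $s(x)$ shows that $\alpha$ has at most logarithmic poles. Taking residues gives $-\varrho(v_I)s=(\operatorname{Res}_{\delta_I}\alpha)s$ on $\delta_I$. The self-adjoint operator $\varrho(v_I)$ has finitely many eigenvalues, all real, and $\delta_I$ is connected. So $\operatorname{Res}_{\delta_I}\alpha$ is a real constant $-\beta_I$.

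A line bundle with a logarithmic connection having residues $r_I$ has first Chern class $-\sum r_I\delta_I$ \cite[Appendix B]{EV}. Thus $c_1(\ml)=\sum\beta_I\delta_I$. Finally, $\alpha_0=\alpha+\sum_{I\in\mb(x)}\beta_I\dlog q_I$ has no residues near $x$, so it is regular there, and \eqref{ODE} follows.
\end{proof}

The $R_I$ are self-adjoint, and $R_I$ annihilates $\ml|_{\delta_I}$. By \eqref{rhoI}, the $R_I$ with $I\in\mb(x)$ commute with each other.

\subsection{The boundary expression attached to a point}

\begin{proposition}\label{Expression}
For $x\in X$, let $u\in\ml_x$ be a unit vector, and put $\tau_I(x)=\langle R_Iu,u\rangle$. Then $\DD=\sum_I\tau_I(x)\delta_I$, and $\tau_I(x)=0$ if $x\in\delta_I$.
\end{proposition}

\begin{proof}
The function $v\mapsto\langle\varrho(v)u,u\rangle$ is a real linear form on $N_{\RR}$, that is, an element $m\in M_{\RR}$. We have $\tau_I(x)=v_I(m)-\beta_I$. By \eqref{div} the class of $\sum v_I(m)\delta_I$ is zero, so the first assertion follows from Lemma \ref{Residues}. If $x\in\delta_I$, then $R_Iu=0$.
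\end{proof}

\begin{example}
Take $\frg=\mathfrak{sl}_2$, $\ell=1$, $n=4$, and all weights equal to $\omega_1$. Then $\dim H=2$, $r=1$, and each $R_I=\Gamma_I/6$ has eigenvalues $0$ and $2/3$. At $x=\delta_{12}$ one finds $(\tau_{12},\tau_{13},\tau_{23})=(0,\frac12,\frac12)$, in agreement with $\deg\DD=1$.
\end{example}

\section{Orders of vanishing along the boundary}\label{Vanishing}

In this section we prove Theorem \ref{Inequality}. The main point is Proposition \ref{Order}: the component of a section of $\ml$ on which $R_I$ has a large eigenvalue must vanish to high order along $\delta_I$.

\subsection{Casimir values in integrable modules}
For $\mu\in P_\ell(\frg)$, let $\mh_\mu=\bigoplus_{d\ge0}\mh_\mu(d)$ be the integrable highest weight module of level $\ell$ for the affine Lie algebra $\hat\frg$. It is graded so that $\mh_\mu(0)=V_\mu$.

\begin{lemma}\label{Kac}
If $d\ge1$ and $V_\nu$ occurs in the $\frg$-module $\mh_\mu(d)$, then
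\[
|c(\nu)-c(\mu)|<2\kappa d.
\]
\end{lemma}

\begin{proof}
Let $\hat\mu$ be the highest weight of $\mh_\mu$, and let $\hat\rho$ be the affine Weyl vector. By \cite[Proposition 11.4(b)]{Kac}, every weight $\hat\nu\neq\hat\mu$ of $\mh_\mu$ satisfies $|\hat\nu+\hat\rho|^2<|\hat\mu+\hat\rho|^2$. If $\hat\nu$ has finite part $\nu$ and occurs in degree $d$, this reads $|\nu+\rho|^2-2\kappa d<|\mu+\rho|^2$. Hence $c(\nu)-c(\mu)<2\kappa d$.

For the other bound, note that $\mh_\mu(d)$ is a quotient of a direct sum of modules $\frg^{\otimes j}\otimes V_\mu$ with $j\le d$. So $\nu-\mu$ is a sum of at most $d$ roots. Every root $\alpha$ satisfies $|(\mu+\rho,\alpha)|\le(\mu+\rho,\theta)\le\kappa-1$. Therefore
\[
c(\nu)-c(\mu)=2(\mu+\rho,\nu-\mu)+|\nu-\mu|^2\ge-2d(\kappa-1).\qedhere
\]
\end{proof}

\subsection{Eigenvalues bound orders of vanishing}
We keep the notation of Section \ref{KZSection}. Let $\pi_{I,k}$ be the orthogonal projection of $\wedge^rH$ onto the $k$-eigenspace of $R_I$.

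\begin{proposition}\label{Order}
If $s$ is a local generator of $\ml$ and $k\ne0$, then $\pi_{I,k}s$ vanishes along $\delta_I$ to order strictly greater than $|k|$.
\end{proposition}

\begin{proof}
The order can be computed on a formal arc transverse to $\delta_I$ at a general point $p$. We use the arc of Section \ref{Sewing}, with parameter $q$. By Lemma \ref{SewingBasis}, the pullback of $\WW$ to this arc has a basis
\[
\psi^a=\sum_{d\ge0}q^d\psi^a_d\in H[[q]],\qquad a=1,\dots,r,
\]
with associated weights $\mu_a\in P_\ell(\frg)$. Each $\psi_d^a$ is a sum of eigenvectors of $\Gamma_I$ with eigenvalues $c(\nu)$, where $V_\nu$ occurs in $\mh_{\mu_a}(d)$. These eigenvalues equal $c(\mu_a)$ when $d=0$. By Lemma \ref{Kac}, they differ from $c(\mu_a)$ by less than $2\kappa d$ when $d\ge1$.

The pullback of $s$ is a unit of $\CC[[q]]$ times
\[
\psi^1\wedge\dots\wedge\psi^r=\sum_{d\geq 0} q^ds_d,\qquad s_d=\sum_{d_1+\dots+d_r=d}\psi^1_{d_1}\wedge\dots\wedge\psi^r_{d_r}.
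\]
Put $b=\sum_ac(\mu_a)$. Then $\Gamma_Is_0=bs_0$ and $R_Is_0=0$, so \eqref{rhoI} gives $R_I=(\Gamma_I-b)/2\kappa$ on $\wedge^rH$. For $d\ge1$ it follows that $s_d$ is a sum of eigenvectors of $R_I$ with eigenvalues of absolute value less than $d$. Hence $\pi_{I,k}s_d=0$ for $0\le d\le|k|$.
\end{proof}

\begin{corollary}\label{OneDivisor}
The vector $\tau(x)$ of Proposition \ref{Expression} is adapted to $(\DD,x)$.
\end{corollary}

\begin{proof}
It remains to check (c). Since $\DD$ is nef, we may assume $\tau_I(x)\ne0$, and so $x\notin\delta_I$. The number $\tau_I(x)=\sum_kk\,\|\pi_{I,k}u\|^2$ is a weighted average of eigenvalues. So there is a $k$ with $|k|\ge|\tau_I(x)|$ and $\pi_{I,k}u\ne0$.

Choose a linear form on $\wedge^rH$ that factors through $\pi_{I,k}$ and is nonzero on $u$. Its restriction to $\ml$ is a global section of $\mathcal O_X(\DD)$ that does not vanish at $x$. By Proposition \ref{Order}, its divisor is $e\delta_I+G$, where $e>|k|$, and $G$ is effective and does not contain $x$. For an irreducible curve $C$ through $x$, both $\delta_I\cdot C$ and $G\cdot C$ are nonnegative. Thus $\DD\cdot C\ge e\,(\delta_I\cdot C)\ge|\tau_I(x)|\,(\delta_I\cdot C)$.
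\end{proof}

\subsection{Sums and limits: Proof of Theorem \ref{Inequality}}

\begin{lemma}\label{Bertini}
Let $\xi$ be twice a very ample class on $X$.
\begin{enumerate}
\item If $Y\subseteq X$ is a subvariety of dimension $k\ge1$, and $y$ is a smooth point of $Y$, then $\xi^{k-1}\cdot Y$ is the class of an irreducible curve through $y$.
\item If $\tau$ is adapted to $(D,x)$, then $|\tau_I|\le D\cdot\xi^{n-4}$ for all $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may assume $k\ge2$. On the blowup of $Y$ at $y$, the pullback of $\xi$ minus the exceptional divisor is very ample. By Bertini's theorem, $k-1$ general members of this linear system intersect in an integral curve. This curve meets the exceptional divisor, and its image in $Y$ is as required. For (2), apply (c) to the curve that (1) gives for $Y=X$ and $y=x$, and use $\delta_I\cdot\xi^{n-4}\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Inequality}]
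Fix $x$, and consider the set of classes $D$ for which some vector is adapted to $(D,x)$. It contains $0$, and by Corollary \ref{OneDivisor} it contains all other conformal blocks divisors. It is stable under positive scaling.

It is also stable under addition. Indeed, (a) and (b) are linear. If $x\notin\delta_I$, then $\delta_I\cdot C\ge0$ for the curves in (c), and the triangle inequality applies. If $x\in\delta_I$, then (c) just says $D\cdot C\ge0$.

Finally, the set is closed. If $D_j\to D$ and $\tau^j$ is adapted to $(D_j,x)$, then the $\tau^j$ are bounded by Lemma \ref{Bertini}(2), and any accumulation point is adapted to $(D,x)$. So the set contains $\CB_n$.
\end{proof}

\section{Finiteness of faces, rays and contractions}\label{FiniteSection}

In this section we deduce Theorems \ref{Perturb} and \ref{Finite} from Theorem \ref{Inequality}, and give two applications.

\subsection{Perturbation: Proof of Theorem \ref{Perturb}}

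\begin{proof}
Since $\Lambda(0)=0$, we may assume $D\ne0$. Let $\mathcal T\subseteq\RR^{\mb}$ be the closure of the set of vectors that are adapted to $(D,x)$ for some $x\in X$. The bound in Lemma \ref{Bertini}(2) does not depend on $x$, so $\mathcal T$ is compact. Every $\tau\in\mathcal T$ satisfies $D=\sum\tau_I\delta_I$. Hence its support $S(\tau)=\{I:\tau_I\ne0\}$ is nonempty, and
\begin{equation}\label{contain}
\Lambda(D)\subseteq\operatorname{span}\{\delta_I:I\in S(\tau)\}.
\end{equation}

Each $\tau\in\mathcal T$ has the open neighborhood
\[
\{\tau'\ :\ |\tau'_I|>\tfrac12|\tau_I|\text{ for all }I\in S(\tau)\},
\]
and finitely many of these cover $\mathcal T$. We obtain supports $S_1,\dots,S_m$ and a number $\epsilon>0$ with the following property: for each $\tau'\in\mathcal T$ there is a $j$ such that $|\tau'_I|\ge\epsilon$ for all $I\in S_j$.

Fix a norm on $\Lambda(D)$. By \eqref{contain} there is a constant $K>0$ such that, for every $j$, each $E\in\Lambda(D)$ can be written as
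\[
E=\sum_{I\in S_j}e_I\delta_I\qquad\text{with}\qquad\sum_{I\in S_j}|e_I|\le K\|E\|.
\]

Now let $C$ be an irreducible curve. Choose $x\in C$, a vector $\tau'$ adapted to $(D,x)$, and $j$ as above. For $I\in S_j$, condition (b) gives $x\notin\delta_I$, and then (c) gives $0\le\delta_I\cdot C\le(D\cdot C)/\epsilon$. Consequently
\[
|E\cdot C|\le\frac{K\|E\|}{\epsilon}\,D\cdot C .
\]
Neither $K$ nor $\epsilon$ depends on $C$. So $D+E$ is nef whenever $\|E\|\le\epsilon/K$.
\end{proof}

\subsection{Proof of Theorem \ref{Finite}}\label{FiniteProof}

\begin{proof}
There are at most $2^{|\mb|}$ subspaces spanned by boundary divisors. Since $\dim\Pic(X)_{\RR}\le|\mb|$, each $\Lambda(D)$ is an intersection of $|\mb|$ of them, with repetitions allowed. So $\Lambda(D)$ is rational, and it takes at most $2^{|\mb|^2}<2^{4^{n-1}}$ values.

Suppose $D,D'\in\CB_n$ and $\Lambda(D)=\Lambda(D')$. By Theorem \ref{Perturb}, both $D-\epsilon D'$ and $D'-\epsilon D$ are nef for small $\epsilon>0$. A face of $\Nef(X)$ that contains one of $D$ and $D'$ therefore contains the other. So they lie in the relative interior of the same face, which proves (1).

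It also follows that $D$ and $D'$ have degree zero on the same curves. A morphism with connected fibers onto a normal projective variety is determined, up to isomorphism of the target, by the curves it contracts. This proves (3).

If $D\in\CB_n$ spans an extremal ray of $\Nef(X)$ and $D\pm E$ are both nef, then $E\in\RR D$. So Theorem \ref{Perturb} gives $\Lambda(D)=\RR D$, which proves (2).
\end{proof}

\subsection{First application: testing ampleness on finitely many curves}\label{FirstApp}

\begin{proof}[Proof of Corollary \ref{Test}]
For (1), suppose that $D\cdot C=0$. Choose $x\in C$ and a vector $\tau$ adapted to $(D,x)$, and let $I\in\mb(C)$. If $x\in\delta_I$, then $\tau_I=0$ by (b). Otherwise $\delta_I\cdot C>0$, and $\tau_I=0$ by (c). So $D$ is a combination of boundary divisors disjoint from $C$. The converse is clear.

For (2), choose one irreducible curve $C_j$ for each subset of $\mb$ that occurs as $\mb(C)$ for an irreducible curve $C$. Suppose that $D\in\CB_n$ is positive on every $C_j$. By (1), $D$ is positive on every curve. We show by induction on $k$ that $D^k\cdot Y>0$ for every subvariety $Y$ of dimension $k\ge 1$. This implies that $D$ is ample, by the Nakai--Moishezon criterion for real classes, due to Campana and Peternell \cite[Theorem 2.3.18]{Laz}.

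Let $k\ge2$, let $y$ be a smooth point of $Y$, and let $\tau$ be adapted to $(D,y)$. Since $D|_Y$ is not numerically trivial, there is an $I\in\mb(Y)$ with $\tau_I\ne0$. Then $y\notin\delta_I$, so $\delta_I\cdot Y$ is a nonzero effective cycle of dimension $k-1$. By Lemma \ref{Bertini}(1) and (c),
\[
D\cdot\xi^{k-1}\cdot Y\ \ge\ |\tau_I|\ \delta_I\cdot\xi^{k-1}\cdot Y
\]
for $\xi$ twice a very ample class. By homogeneity, this holds for every ample rational class $\xi$. Letting $\xi$ tend to $D$, we get $D^k\cdot Y\ge|\tau_I|\,D^{k-1}\cdot(\delta_I\cdot Y)$, which is positive by induction.
\end{proof}

\subsection{Second application: positive genus}\label{SecondApp}

Bundles of conformal blocks are defined in every genus. Their first Chern classes need not be nef when $g>0$ \cite{Fakh}, so we allow them to be corrected by the Hodge class and by $\delta_{\rm irr}$. Let $\CB_{g,n}\subseteq\Pic(\Mb_{g,n})_{\RR}$ be the closed convex cone generated by all conformal blocks divisors and all real multiples of these two classes.

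\begin{corollary}\label{Genus}
Suppose $g+n\ge4$. Then $\CB_{g,n}$ meets the relative interiors of only finitely many faces of $\Nef(\Mb_{g,n})$. In particular, it contains only finitely many extremal rays of that cone.
\end{corollary}

\begin{proof}
Let $\iota:\Mb_{0,g+n}\to\Mb_{g,n}$ attach a pointed nodal cubic at each of $g$ marked points. By \cite[Theorem 0.3]{GKM}, a class $D$ is nef if and only if $\iota^*D$ is nef and $D$ is nonnegative on the finitely many one-dimensional strata. By factorization \cite[Proposition 2.4]{Fakh}, $\iota$ pulls a bundle of conformal blocks back to a direct sum of genus zero bundles of conformal blocks. The Hodge class and $\delta_{\rm irr}$ pull back to zero. Hence $\iota^*\CB_{g,n}\subseteq\CB_{g+n}$.

For a nef class $D\in\CB_{g,n}$, let $\Lambda'(D)$ be the space of classes $E$ such that $\iota^*E\in\Lambda(\iota^*D)$, and such that $E\cdot F=0$ for every one-dimensional stratum $F$ with $D\cdot F=0$. Then $D\in\Lambda'(D)$, and $\Lambda'(D)$ takes finitely many values. By Theorem \ref{Perturb} and the criterion just quoted, $D+E$ is nef for all small $E\in\Lambda'(D)$. As in Section \ref{FiniteProof}, classes with the same $\Lambda'$ lie in the relative interior of the same face.
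\end{proof}

\section{The fibers of $\phi_{\DD}$}\label{FiberSection}

We return to the notation of Section \ref{KZSection}. Theorem \ref{Fibers} will follow from a uniqueness statement for the KZ equation.

\begin{proposition}\label{Constant}
Let $L\subseteq N_{\QQ}$ be a subspace, and let $x\in U_L$. Suppose that $\varrho(L)$ preserves $\ml_x$. Then $\phi_{\DD}$ is constant on the connected component $Z'$ of $\chi_L^{-1}(\chi_L(x))$ that contains $x$.
\end{proposition}

At points of $\operatorname{M}_{0,n}$ this comes down to uniqueness for ordinary differential equations. At the boundary the equation is singular, and a solution could leave the line $\ml_x$ in the direction of an eigenvector of the residue with positive integer eigenvalue. Proposition \ref{Order} rules this out.

\subsection{Proof of Proposition \ref{Constant}}
Let $t\mapsto\gamma(t)$ be a germ of a holomorphic arc in $Z'$ with $\gamma(0)=x$. Let $s$ generate $\ml$ near $x$, and write $\sigma(t)=s(\gamma(t))=\sum_j\sigma_jt^j$. In Steps I--III we show that $\sigma(t)\in\ml_x$ for all $t$.

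\subsubsection{Step I: The equation along the arc}
Choose the basis $\{m_a\}$ of $M$ so that $m_1,\dots,m_b$ is a basis of $M_L$. Then $m_a^\vee\in L$ for $a>b$. Since $x\in U_L$, we have $v_I\in L$ for all $I\in\mb(x)$. So for $a\le b$ we have $\eta_a=\dlog\chi^{m_a}$, and hence $\gamma^*\eta_a=0$.

Let $\mb'$ be the set of $I\in\mb(x)$ for which $q_I\circ\gamma$ is not identically zero, and let $e_I\ge1$ be its order of vanishing. For every $I\in\mb(x)$, the vector $R_Is$ is divisible by $q_I$. The term $R_Is\,\dlog q_I=(R_Is/q_I)\,dq_I$ in \eqref{ODE} is thus a regular form, and it pulls back to zero if $I\notin\mb'$. Pulling back \eqref{ODE}, we obtain
\begin{equation}\label{ArcODE}
t\,\frac{d\sigma}{dt}=\big(R+t\,Q(t)\big)\sigma,\qquad R=\sum_{I\in\mb'}e_IR_I,
\end{equation}
where $Q$ is holomorphic with values in $\varrho(L_{\CC})+\CC\cdot\operatorname{Id}$. The operators $Q(t)$ preserve $\ml_x$. The operator $R$ is self-adjoint and annihilates $\ml_x$.

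\subsubsection{Step II: The first coefficient outside $\ml_x$}
Suppose that some $\sigma_k$ is not in $\ml_x$, and take $k$ minimal. Then $k\ge1$, and comparing coefficients of $t^k$ in \eqref{ArcODE} gives $(k-R)\sigma_k\in\ml_x$. Decompose $\sigma_k$ into eigenvectors of $R$. The component with eigenvalue $0$ lies in $\ml_x$, and the components with eigenvalues other than $0$ and $k$ vanish. So the component with eigenvalue $k$ is nonzero. In other words, the projection of $\sigma(t)$ to the $k$-eigenspace of $R$ has a nonzero coefficient of $t^k$.

\subsubsection{Step III: Orders of vanishing}
The $R_I$ with $I\in\mb'$ commute. The $k$-eigenspace of $R$ is the sum of their joint eigenspaces with eigenvalues $(k_I)$ satisfying $\sum e_Ik_I=k$. In each such tuple some $k_I$ is nonzero.

By Proposition \ref{Order}, the projection of $s$ to such a joint eigenspace is divisible by $\prod_{I\in\mb'} q_I^{a_I}$, where $a_I>|k_I|$ if $k_I\ne0$, and $a_I=0$ otherwise. Its order along $\gamma$ is therefore at least $\sum e_Ia_I>k$. This contradicts Step II. Hence $\phi_{\DD}\circ\gamma$ is constant.

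\subsubsection{The final step}
Let $Z_0=\{y\in Z':\ml_y=\ml_x\}$, a Zariski closed subset of $Z'$. Every point of $Z_0$ satisfies the hypotheses placed on $x$. If $Z_0\neq Z'$, then by connectedness some irreducible component of $Z'$ meets $Z_0$ without being contained in it. This component contains an arc that starts in $Z_0$ and does not lie in $Z_0$, contrary to Steps I--III. \qed

\subsection{Proof of Theorem \ref{Fibers}}

\begin{proof}
If $\operatorname{rk}\VV=0$, then $Z=X$ and $L=N_{\QQ}$, and there is nothing to prove. Otherwise, fix $x\in Z$. For $I\in\mb(Z)$ choose $p\in Z\cap\delta_I$. Then $\ml_p=\ml_x$, so $\varrho(v_I)$ preserves $\ml_x$ by Lemma \ref{Residues}. Hence $\varrho(L)$ preserves $\ml_x$.

By the definition of $L$ we have $Z\subseteq U_L$. Since $Z$ is projective and connected, $\chi_L$ is constant on it. So $Z$ is contained in the connected component $Z'$ of a fiber of $\chi_L$. By Proposition \ref{Constant}, $\phi_{\DD}$ is constant on $Z'$, and therefore $Z'=Z$.
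\end{proof}

\subsection{Nonvanishing}
The case $L=N_{\QQ}$ bears on \cite[Question 1.1]{BGM}, which asks when $\DD$ is nonzero. It shows that this can be decided at any single stable curve.

\begin{corollary}\label{Nonvanishing}
Let $x\in X$ be any point. The following are equivalent:
\begin{enumerate}
\item $\DD_{\frg,\vec\lambda,\ell}=0$.
\item The subspace $\WW_x\subseteq H$ is preserved by all the $\Omega_{ij}$.
\item The morphism $\phi_{\DD}$ is constant on some connected closed subset $Y\subseteq X$ for which the $v_I$ with $I\in\mb(Y)$ span $N_{\QQ}$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume $r>0$. If (1) holds, then $\phi_{\DD}$ is constant, and (3) holds with $Y=X$. The constant line $\ml$ is then preserved by every $\varrho(v_I)$, which gives (2). For $L=N_{\QQ}$ we have $U_L=X$, and $\chi_L$ is constant. So (2) implies (1) by Proposition \ref{Constant}, and (3) implies (1) by Theorem \ref{Fibers}.
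\end{proof}

If $x$ is a zero-dimensional stratum, then $\WW_x$ is assembled from three-point blocks by factorization, and condition (2) involves no moduli.

\subsection{A particular example}
Let $\DD=\DD_{\mathfrak{sl}_2,\omega_1^6,2}$. Its contraction is the map from $\Mb_{0,6}$ to the Segre cubic $(\mathbb P^1)^6/\!\!/\operatorname{SL}_2$ \cite[Section 4]{Fakh}, and $Z=\delta_{123}$ is the fiber over a node. Here $M_L$ consists of the $m\in M$ supported on pairs $\{i,j\}$ with $i\le3<j$. The corresponding units are generated, up to sign, by the cross-ratios
\[
\frac{(z_i-z_j)(z_{i'}-z_{j'})}{(z_i-z_{j'})(z_{i'}-z_j)},\qquad i<i'\le3<j<j',
\]
and $Z$ is the locus where all of them are equal to $1$.

\section{Appendix}\label{Appendix}

We record two standard facts about conformal blocks, in the form used above.

\subsection{The KZ connection preserves conformal blocks}
Let $z=(z_1,\dots,z_n)$ be distinct points of $\CC$. Let $e\in\frg$ be a root vector for $\theta$, and put $T=\sum_iz_ie^{(i)}$. By \cite[Proposition 4.1]{Beauville} and \cite{FSV},
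\[
\WW_z=\{\psi\in H:\ T^{\ell+1}\psi=0\}.
\]
The next lemma is well known \cite{KZ,TUY,FSV}. We include the computation to fix signs.

\begin{lemma}\label{KZ}
The connection $d-\frac1\kappa\sum_{i<j}\Omega_{ij}\dlog(z_i-z_j)$ preserves $\WW$.
\end{lemma}

\begin{proof}
Put $G_i=\sum_{j\ne i}\Omega_{ij}/(z_i-z_j)$ and $\Gamma=\Gamma_{\{1,\dots,n\}}$. Since $\Omega_{ij}$ commutes with $e^{(i)}+e^{(j)}$, we have $[G_i,T]=\frac12[\Gamma,e^{(i)}]$. For $\psi\in H$, the vectors $T^j\psi$ and $e^{(i)}T^j\psi$ are killed by the positive root vectors of $\frg$, and they have weights $j\theta$ and $(j+1)\theta$. As $c((j+1)\theta)-c(j\theta)=2(2j+h^\vee)$, we get
\[
[G_i,T^{\ell+1}]\psi=\sum_{j=0}^{\ell}(2j+h^\vee)\,e^{(i)}T^\ell\psi=\kappa(\ell+1)\,e^{(i)}T^\ell\psi=\kappa\,\frac{\partial T^{\ell+1}}{\partial z_i}\psi.
\]
So $\kappa\,\partial/\partial z_i-G_i$ commutes with $T^{\ell+1}$ on $H$-valued functions.
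\end{proof}

\subsection{Sewing}\label{Sewing}
Let $p\in\delta_I$ be a curve with two components $C'$ and $C''$, where $C'$ carries the points marked by $I$. Choose coordinates $w'$ on $C'$ and $w''$ on $C''$ that vanish at the node. Consider the family $w'w''=q$, in which each marked point keeps its coordinate. It defines a formal arc $\operatorname{Spec}\CC[[q]]\to X$ that is transverse to $\delta_I$ at $p$.

Let $\mu\in P_\ell(\frg)$. Let $\Phi'$ be a conformal block on $C'$ with weight $\mu$ at the node. This is a linear form on $\bigotimes_{i\in I}\mh_{\lambda_i}\otimes\mh_\mu$ invariant under $\frg$-valued functions that are regular away from the marked points and the node. In particular it is $\frg$-invariant. Let $\Phi''$ be a conformal block on $C''$ with weight $\mu^*$ at the node.

The sewing theorem (\cite[Section 6.2]{TUY}, see also \cite[Section 6]{Looijenga}) provides elements $\varepsilon_d\in\mh_\mu(d)\otimes\mh_{\mu^*}(d)$ such that
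\begin{equation}\label{sew}
v'\otimes v''\ \longmapsto\ \sum_{d\ge0}q^d\,(\Phi'\otimes\Phi'')(v'\otimes\varepsilon_d\otimes v'')
\end{equation}
is a conformal block for the family. Moreover, setting $q=0$ gives the factorization isomorphism from the direct sum, over $\mu$, of the spaces of tensors $\Phi'\otimes\Phi''$ onto $\WW_p$.

\begin{lemma}\label{SewingBasis}
The pullback of $\WW$ to the arc has a basis $\psi^a=\sum_dq^d\psi_d^a\in H[[q]]$, $a=1,\dots,r$, with the following property. For each $a$ there is a weight $\mu_a\in P_\ell(\frg)$ such that every $\psi_d^a$ is a sum of eigenvectors of $\Gamma_I$ with eigenvalues $c(\nu)$, where $V_\nu$ occurs in $\mh_{\mu_a}(d)$.
\end{lemma}

\begin{proof}
Let $\mu$ vary, and let $\Phi'$ and $\Phi''$ run through bases. The sections \eqref{sew} form a basis at $q=0$, and hence over $\CC[[q]]$. The inclusion of $\WW$ in $H\otimes\mathcal O_X$ is given by restricting linear forms to $\bigotimes_iV_{\lambda_i}$.

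Since $\Phi'$ is $\frg$-invariant, applying $\Gamma_I$ to $v'$ in \eqref{sew} has the same effect as applying the Casimir operator of $\frg$ to the first factor of $\varepsilon_d$. So the coefficient of $q^d$ is annihilated by $\prod_\nu(\Gamma_I-c(\nu))$, where $V_\nu$ runs over the constituents of $\mh_\mu(d)$. As $\Gamma_I$ is diagonalizable, the lemma follows.
\end{proof}

\end{document}
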